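# The gamma matrices of prehomogeneous vector spaces with connected generic stabilizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a reductive prehomogeneous vector space over a number field whose generic stabilizer is connected and reductive. We attach to it a finite family of virtual Artin representations. At every place and for every quasi-character, the Fourier transform of a complex power of the relative invariants is given by the corresponding product of Artin gamma factors. After twisting by the characters of the set of open orbits, this yields the whole gamma matrix over every $p$-adic field, residual characteristic $2$ included. The same family gives the Bernstein–Sato polynomials and the unramified zeta integrals. The proof uses no classification and no hypothesis on the singular orbits.

## Introduction

The fundamental theorem of M. Sato's theory expresses the Fourier transform of a complex power of a relative invariant through complex powers of the dual invariant. It does not say what the coefficients are. Over $\mathbb C$ they are given by the Bernstein–Sato polynomial [I2], and over finite fields by products of Gauss sums [DG]. Over $p$-adic fields they have been found one family at a time. We give a uniform answer when the generic stabilizer is connected.

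**1.** Let $k$ be a number field and $G\subset GL(V)$ a connected reductive $k$-group with an open orbit $\Omega$ in $V=k^n$. Fix $x_0\in\Omega(k)$. *We assume throughout that the stabilizer $H$ of $x_0$ is connected and reductive.*

Let $\mathbf f=(f_1,\dots,f_r)$ be the $k$-irreducible relative invariants, with characters $\chi_i$ and degrees $d_i$. Put $f=\prod f_i$, $\mathbf d=(d_i)$ and $d=\deg f$. The map $\phi=d\log f$ is an equivariant isomorphism of $\Omega$ onto the open orbit $\Omega^*\subset V^*$. We normalize the dual invariants by $f_i^*(\phi(x))f_i(x)=1$. We have $\det=\prod\chi_i^{\delta_i}$ with $\delta_i\in\mathbb Z$.

Let $\mathcal P$ be the group of Galois-invariant homomorphisms $\pi_1(H)\to\mathbb Q/\mathbb Z$. Each $\kappa\in\mathcal P$ defines, at each place $v$, a $G(k_v)$-invariant function $\kappa_v$ on $\Omega(k_v)$, which we carry to $\Omega^*(k_v)$ by $\phi$. One element $\epsilon\in\mathcal P$ gives the Hasse invariant of the Hessian $Q_x$ of $\log f$, relative to its value at $x_0$ (§1.2).

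Fix a nontrivial character $\psi=\otimes\psi_v$ of $\mathbb A/k$, use self-dual measures, and put $\hat\Phi(y)=\int\Phi(x)\psi_v(\langle x,y\rangle)\,dx$. For a tuple $\pi=(\pi_1,\dots,\pi_r)$ of quasi-characters of $k_v^\times$, let $\pi^*=(\pi_i^{-1}|\cdot|^{-\delta_i})_i$ and
$$Z_v^\kappa(\Phi,\pi)=\int_{\Omega(k_v)}\Phi(x)\,\kappa_v(x)\prod_i\pi_i(f_i(x))\,dx .$$
Define $Z_v^{*\kappa}$ in the same way on $V^*$.

Functional equations for these integrals go back to Sato and Shintani [SS] over $\mathbb R$. Igusa [I1] and F. Sato [Sa] obtained them over $p$-adic fields, under finiteness hypotheses on the singular orbits. For classified families with a single rational open orbit, Igusa [I3], Hosokawa [Ho] and Wakatsuki [Wa] found by calculation that the coefficient is a product of Tate factors matching the $b$-function. Muller [Mu] computed the coefficients for spaces of parabolic type with $\mathfrak g_3=0$, often assuming odd residual characteristic, and noted the link between their poles and the roots of the $b$-function.

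Two earlier works are closest in method. H. Saito [Sai] wrote the global zeta function as a finite sum of Euler products when $H$ is connected. Kazhdan and Polishchuk [KP] combined stationary phase with a global argument to show that, for their "nice" representations, the Fourier transform preserves stability up to a sign; they also diagonalized the gamma matrix of symmetric matrices of odd size. We use both ideas. The point here is to evaluate the coefficients in general.

**2.** For $\lambda\in\mathbb N^r$ write $\bar\lambda=\sum\lambda_i$ and $\pi^\lambda=\prod\pi_i^{\lambda_i}$. Put $(x)_j=x(x+1)\cdots(x+j-1)$. Let $\gamma_v(s,\rho)=\varepsilon_v(s,\rho,\psi_v)L_v(1-s,\rho^\vee)/L_v(s,\rho)$ be the usual local factor [De].

For a connected reductive group $R$, let $\mathsf M_a(R)$ be the Galois module of indecomposable Weyl group invariants of degree $a$ [Gr]. Put $\mathsf M_a=\mathsf M_a(G)-\mathsf M_a(H)$.

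**Theorem.** *Let $\kappa\in\mathcal P$. There is a finite family of virtual Artin representations $N_{\lambda,a}$ over $k$, indexed by $\lambda\in\mathbb N^r\setminus\{0\}$ and integers $a\ge1$, with the following properties. Each $N_{\lambda,a}$ is a true representation on every cyclic subgroup. Put $n_{\lambda,a}=\dim N_{\lambda,a}$ and $\alpha_i=\prod_{\lambda,a}\bar\lambda^{\,\lambda_in_{\lambda,a}}$.*

*(i) For almost all $v$,*
$$Z_v^\kappa(1_{\mathcal O_v^n},|\cdot|^{\mathbf s})=\operatorname{vol}\Omega(\mathcal O_v)\prod_{\lambda,a}L_v(\lambda\cdot\mathbf s+a,N_{\lambda,a}).$$

*(ii) For every place $v$, every $\pi$ and every Schwartz–Bruhat function $\Phi$, we have $Z_v^{*\kappa\epsilon}(\hat\Phi,\pi^*)=\gamma_v^\kappa(\pi)Z_v^\kappa(\Phi,\pi)$, where*
$$\gamma_v^\kappa(\pi)=c_v\prod_i\pi_i(\alpha_i)\prod_{\lambda,a}\gamma_v(a,\pi^\lambda\otimes N_{\lambda,a}).\tag{A}$$
*The constant $c_v$ does not depend on $\pi$, and $\prod_vc_v=1$. At finite places it is given by formula (5.4).*

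*(iii) For every $\mathbf m\in\mathbb N^r$,*
$$\mathbf f^{*\mathbf m}(\partial)\,\mathbf f^{\mathbf s+\mathbf m}=\alpha^{-\mathbf m}\prod_{\lambda,a}\bigl((\lambda\cdot\mathbf s+a)_{\lambda\cdot\mathbf m}\bigr)^{n_{\lambda,a}}\ \mathbf f^{\mathbf s}.$$

*(iv) If $\kappa=1$, then $\sum_\lambda N_{\lambda,a}=\mathsf M_a$ for every $a$.*

For split groups and $\kappa=1$, the gamma factor therefore has one Tate factor for each degree of $G$ that remains after removing the degrees of $H$.

Every such space over a $p$-adic field $F$ comes from a number field, in such a way that the $\kappa_v$ give all characters of the finite abelian group $E$ of orbits in $\Omega(F)$ (§6.1). The full gamma matrix, indexed by orbits, is then
$$\Gamma_{O',O}(\pi)=\frac{\epsilon_v(O')}{|E|}\sum_{\kappa_v\in\hat E}\kappa_v(O)\,\kappa_v(O')^{-1}\,\gamma^\kappa_v(\pi).\tag{B}$$

The result has three limits.

- Connectedness cannot be dropped. For a quadratic form in an odd number $n\ge3$ of variables, the unramified integral has the numerator $1-q^{-n-s}$, so (i) fails.
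- At real places the $\kappa_v$ need not separate the orbits, and (ii) gives only the corresponding part of the matrix.
- The $N_{\lambda,a}$ are determined by (i), but we have no closed formula for them. In the examples of Table 1 they are forced by (iii) and (iv).

**3.** The paper is organized as follows.

- *Section 1* recalls the geometry of the open orbit and the Galois cohomology that we need.
- *Section 2* contains two local computations: a descent that removes the split centre of $H$, and a stationary phase formula.
- *Section 3* derives a global functional equation from Poisson summation.
- *Section 4* applies it over $\mathbb F_q(t)$. A certain Euler product stays a polynomial when any finite set of its factors is removed. This forces the local integrals to have no zeros, and leads to (i) and (iv).
- *Section 5* applies it over $k$ and proves (ii) and (iii), following Deligne's global method for local constants.
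- *Section 6* gives (B), a consequence for poles, and examples.

## 1. Orbits and their characters

### 1.1 Recollections

We use the following facts ([Ki], [Gy]). The open orbits are $\Omega=\{f\ne0\}$ and $\Omega^*=\{f^*\neq0\}$, where $f^*=\prod f_i^*$ and the $f_i^*$ are polynomials. A character of $G$ trivial on $H$ is the character of a relative invariant.

For $\mathbf m\in\mathbb N^r$ we have $\mathbf f^{*\mathbf m}(\partial)\mathbf f^{\mathbf s+\mathbf m}=b_{\mathbf m}(\mathbf s)\mathbf f^{\mathbf s}$. The polynomial $b_{\mathbf m}$ has degree $\mathbf d\cdot\mathbf m$, and its leading form does not vanish at points with positive coordinates. Up to a constant, $b_{\mathbf m}(s\mathbf m)$ is the Bernstein–Sato polynomial of $\mathbf f^{\mathbf m}$.

The form $Q_x$ is the differential of $\phi$, so it is nondegenerate. It is equivariant, so $H\subset SO(Q_{x_0})$ and the $\delta_i$ are integers. The number $\Delta=\mathbf f(x)^{2\delta}\det Q_x$ does not depend on $x$, and $\delta\cdot\mathbf d=n$.

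Differentiating $f^*(\phi(x))f(x)=1$ and using Euler's identity shows that $d\log f^*$ is the inverse of $\phi$. Hence, at the point $c\,\phi(x)$, the gradient of $\log f^*$ is $x/c$ and its Hessian is $c^{-2}Q_x^{-1}$.

The integrals $Z_v^\kappa(\Phi,\pi|\cdot|^{\mathbf s})$ continue meromorphically in $\mathbf s$. At finite places they are rational in the $q_v^{-s_i}$ [Sa].

### 1.2 Galois cohomology

Let $R$ be a connected reductive group over a local or global field $K$. There is a functorial map from $H^1(K,R)$ to an abelian group $H^1_{ab}(K,R)$, with the following properties ([Bo], [BK]).

- **(C1)** If $K$ is local and non-archimedean, the map is bijective. Both sides equal the torsion subgroup of the Galois coinvariants of $\pi_1(R)$.
- **(C2)** If $K$ is global, $H^1(K,R)$ is the fibre product of $H^1_{ab}(K,R)$ and $\prod_{v|\infty}H^1(K_v,R)$ over $\prod_{v|\infty}H^1_{ab}(K_v,R)$.
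- **(C3)** If $K$ is global, the map $H^1_{ab}(K,R)\to\bigoplus_vH^1_{ab}(K_v,R)$ has finite kernel and finite cokernel.

We also use that Tamagawa numbers are invariant under inner twisting. For number fields this is [Ko], completed by Chernousov's theorem for $E_8$. For function fields it is [Ro], which rests on work of Gaitsgory and Lurie.

An element $\kappa\in\mathcal P$ of order dividing $h$ defines a central extension of $H$ by $\mu_h$. The $H$-torsor $G\to\Omega$ then gives a class $\beta\in H^2(\Omega,\mu_h)$. We put
$$\kappa_v(x)=\exp(2\pi i\operatorname{inv}_v\beta(x)).$$
The boundary map $H^1(K,H)\to H^2(K,\mu_h)$ factors through a homomorphism on $H^1_{ab}(K,H)$. Under (C1) it is given by $\kappa$, up to sign.

Let $\epsilon$ correspond to the pull-back to $H$ of the spin cover of $SO(Q_{x_0})$. The form $Q_x$ is the twist of $Q_{x_0}$ by the class of $x$ in $H^1(k_v,H)$. So the two forms have the same discriminant, and their Hasse invariants differ by $\epsilon_v(x)$. Write $\mathbf w(B)$ for the Weil index of $z\mapsto\psi_v(B(z,z)/2)$ [We]. Then
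$$\mathbf w(cQ_x)=\epsilon_v(x)\,\mathbf w(cQ_{x_0})\qquad(c\in k_v^\times).\tag{1.1}$$

### 1.3 Good places

Outside a finite set of places, $G$ and $H$ have reductive models with connected fibres. The isomorphisms $G/H\simeq\Omega\simeq\Omega^*$ and a given class $\beta$ extend to these models. We call such places *good*, and enlarge the excluded set when needed.

At a good place, Lang's theorem gives $\Omega(\mathcal O_v)=G(\mathcal O_v)x_0$. Steinberg's formula then gives
$$\operatorname{vol}\Omega(\mathcal O_v)=\prod_a\det(1-q_v^{-a}\mathrm{Fr}_v\mid\mathsf M_a).\tag{1.2}$$

In §2.1 and §3, the field $K$ is either $k$ or $\mathbb F_q(t)$, where $\mathbb F_q$ is a good residue field. In the second case we use the reduction of $(G,V)$.

## 2. Decomposition of the measures and stationary phase

### 2.1 Descent to a Levi subgroup

If $H$ has rational characters, the usual global zeta integral diverges. We remove them by a descent in the style of Harish-Chandra.

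Let $A$ be the maximal $K$-split torus in the centre of $H$, and let $M\supset H$ be its centralizer in $G$. A generic cocharacter of $A$ gives a parabolic subgroup $P=MU$ and decompositions by the sign of the weights,
$$\mathfrak g=\mathfrak u^-\oplus\mathfrak m\oplus\mathfrak u,\qquad V=V_-\oplus V_0\oplus V_+,\qquad V_0=V^A.$$
Put $\Omega_0=\Omega\cap V_0$. For $z\in V_0$, let $J(z)$ be the determinant of the map $\mathfrak u^-\to V_-$, $X\mapsto Xz$.

Choose a maximal compact subgroup $\mathbf K_v$ with $G(K_v)=\mathbf K_vP(K_v)$, equal to $G(\mathcal O_v)$ at good places. Put
$$\Phi^P(z)=\int_{\mathbf K_v}\int_{V_+}\pi(\chi(g))\,\Phi(g(z+z'))\,dz'\,dg,\qquad\varrho=\pi(\mathbf f)\,|J|,$$
where $\chi=(\chi_i)$. Define the starred objects in the same way, using $V^*$, $\mathbf f^*$ and $\pi^*$.

**Lemma 2.1.1.**

1. *$\Omega_0$ is the $M$-orbit of $x_0$. Over $K$ and over each $K_v$, the rational $M$-orbits in $\Omega_0$ correspond bijectively to the rational $G$-orbits in $\Omega$.*
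2. *There is a constant $C_v>0$, the same for $V$ and $V^*$, such that for every $G(K_v)$-invariant function $\kappa_v$,*
$$Z_v^\kappa(\Phi,\pi)=C_v\int_{\Omega_0(K_v)}\Phi^P\kappa_v\,\varrho\,dz.$$
3. *The Fourier transform of $\Phi^P$ is $(\hat\Phi)^P$.*
4. *If $\varrho$ transforms under $M(K_v)$ by the character $\xi$, then $\varrho^*$ transforms by $\xi\,|\det_{V_0}|$.*

*Proof.* For $z\in\Omega_0$, the map $\mathfrak g\to V$, $X\mapsto Xz$, is onto and $A$-equivariant. So all $M$-orbits in the irreducible variety $\Omega_0$ are open, and there is only one.

Since $A$ centralizes the stabilizer of $z$, the maps $\mathfrak u\to V_+$ and $\mathfrak u^-\to V_-$ are bijective. The orbit $Uz$ is thus open in $z+V_+$. It is also closed, so $U\simeq z+V_+$. Hence $\Omega\simeq G\times^P(\Omega_0+V_+)$. This gives (1), because $G\to G/P$ is onto on rational points.

The open immersion $U^-\times\Omega_0\times V_+\to\Omega$ has Jacobian $J(z)$. Replacing the integral over $U^-$ by one over $\mathbf K_v$ gives (2).

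The annihilator of $V_0\oplus V_+$ is $V_+^*$, the part of $V^*$ of positive weight. This gives (3).

Finally, $J$ has character $\det_{V_-}/\det_{\mathfrak u^-}$ and $J^*$ has character $1/(\det_{V_+}\det_{\mathfrak u^-})$. The function $\pi^*(\mathbf f^*)$ transforms by $\pi(\chi)|\det_V|$. This gives (4). □

If $\Phi$ vanishes off $\Omega$, then $\Phi^P$ vanishes off $\Omega_0$. At a good place, with $\pi$ unramified, we have $1_{\mathcal O_v^n}^P=1_{V_0(\mathcal O_v)}$ and $C_v=\operatorname{vol}\Omega(\mathcal O_v)/\operatorname{vol}\Omega_0(\mathcal O_v)$.

### 2.2 Very ramified characters

Let $F=k_v$ be non-archimedean. The scalars preserving each of the finitely many orbits in $\Omega(F)$ form a subgroup $\mathcal C\subset F^\times$ of finite index.

We call $\pi$ *deep, with parameter $c\in\mathcal C$*, if $|c|$ is large and
$$\pi_i(z)=\psi_v(c\log z)\quad\text{for all } i \text{ and all } z \text{ with } |z-1|\le|c|^{-2/5}.$$
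The required size of $|c|$ will depend only on $F$, $\psi_v$ and finitely many data attached to $V$. Deep characters exist for every large $c\in\mathcal C$. They remain deep after an unramified twist, and after any fixed twist when $|c|$ is large enough.

The following computation is of the same kind as those in [KP] and [CH].

**Lemma 2.2.1.** *Let $x\in\Omega(F)$ and let $\pi$ be deep. There is a function $\Phi_x$, depending only on $x$ and $c$, which is supported in $G(F)x$ and whose Fourier transform is supported in $G(F)\phi(x)$. It satisfies $Z^1_v(\Phi_x,\pi)\ne0$ and*
$$\frac{Z_v^{*1}(\hat\Phi_x,\pi^*)}{Z_v^1(\Phi_x,\pi)}=|\Delta|^{1/2}\,\mathbf w(cQ_x)^{-1}\,|c|^{-n/2}\,\psi_v(cd)\prod_i\pi_i(c)^{-d_i}.\tag{2.1}$$

*Proof.* Choose a ball $\Lambda$ around $0$, of radius $\asymp|c|^{-1/2}$, on which $\psi_v(cQ_x(z,z)/2)=1$. Its dual lattice $\Lambda^\perp$ has radius $\asymp|c|^{1/2}$. Put $y=c\phi(x)$, so that $\langle x,y\rangle=cd$. Define
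$$\Phi_x(x+z)=1_\Lambda(z)\,\psi_v(-\langle z,y\rangle).$$
Then $\hat\Phi_x(y+\zeta)=\operatorname{vol}(\Lambda)\,1_{\Lambda^\perp}(\zeta)\,\psi_v(cd+\langle x,\zeta\rangle)$. The assertions on supports follow, since $c\in\mathcal C$.

Expand $c\log f$ at $x$ and $c\log f^*$ at $y$. On the two supports, the terms of order at least three are $O(|c|^{-1/2})$ and do not contribute. The linear terms cancel against the phases. Hence $Z_v^1(\Phi_x,\pi)=\operatorname{vol}(\Lambda)\pi(\mathbf f(x))$, and
$$Z_v^{*1}(\hat\Phi_x,\pi^*)=\operatorname{vol}(\Lambda)\,\psi_v(cd)\,\pi^*(\mathbf f^*(y))\int_{\Lambda^\perp}\psi_v\bigl(-\tfrac12(cQ_x)^{-1}(\zeta,\zeta)\bigr)\,d\zeta .$$
By Weil's formula, the last integral is $\mathbf w(cQ_x)^{-1}|\det cQ_x|^{1/2}$. Substituting $f_i^*(y)=c^{d_i}/f_i(x)$ gives (2.1). □

## 3. Global zeta functions

### 3.1 Counting rational orbits

**Lemma 3.1.1.** *There is a finite group $\mathcal K$ of families $\kappa=(\kappa_v)_v$ of $G(K_v)$-invariant functions on $\Omega(K_v)$, containing the families defined in §1.2, with the following properties.*

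1. *For finite $v$, the orbits in $\Omega(K_v)$ form a finite abelian group $E_v$, whose origin is the orbit of $x_0$. The $\kappa_v$ are characters of $E_v$.*
2. *For $z\in\Omega_0(\mathbb A_K)$, the number of $M(K)$-orbits in $M(\mathbb A_K)z\cap\Omega_0(K)$ is a positive constant times $\sum_{\kappa\in\mathcal K}\prod_v\kappa_v(z_v)$.*
3. *If $\kappa\ne1$, then $\kappa_v\neq1$ for infinitely many $v$.*

*Proof.* For $L=K$ or $K_v$, let $E(L)$ be the kernel of $H^1_{ab}(L,H)\to H^1_{ab}(L,M)$. Each point of $\Omega_0(L)$ has an invariant in $E(L)$. By (C1), $E(K_v)$ is the set of orbits when $v$ is finite.

By (C3), the homomorphism $E(K)\to\bigoplus_vE(K_v)$ has finite kernel and finite cokernel. Let $\mathcal K$ consist of the families of functions induced by the characters of the cokernel. We extend them to $\Omega$ by Lemma 2.1.1(1). The reciprocity law for Brauer groups shows that $\mathcal K$ contains the families of §1.2.

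Two adelic points lie in the same orbit if and only if they do so at each place, by §1.3. By (C1) and (C2), applied to $H$ and to $M$, the rational orbits in $M(\mathbb A_K)z$ correspond to the elements of $E(K)$ lying over the invariant of $z$. Their number is the order of the kernel if this invariant is in the image, and zero otherwise. This proves (2).

We have $\prod_v\kappa_v(x)=1$ for $x\in\Omega(K)$. Suppose that $\kappa_v=1$ outside a finite set $S$. Since $\Omega(K)$ is dense in $\prod_{v\in S}\Omega(K_v)$, the product $\prod_{v\in S}\kappa_v$ is identically $1$. As $\kappa_v(x_0)=1$ for every $v$, each $\kappa_v$ is trivial. □

We call a nonempty finite set $\Sigma$ of finite places *separating* if no $\kappa\ne1$ in $\mathcal K$ is trivial at all places of $\Sigma$. By (3), such a set can be chosen disjoint from any given finite set.

### 3.2 The abstract functional equation

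Let $\pi$ be a tuple of Hecke quasi-characters of $K$. Let $S$ be a finite set containing the archimedean places, the bad places, and the places where $\pi$ or $\psi$ ramifies. Put
$$D^{\kappa,S}(\pi)=\prod_{v\notin S}\frac{Z_v^\kappa(1_{\mathcal O_v^n},\pi_v)}{\operatorname{vol}\Omega(\mathcal O_v)},$$
and define $D^{*\kappa,S}$ likewise. If all $\pi_i$ have real part at least $\sigma>1$, the factor at $v$ is $1+O(q_v^{-\sigma})$. So the product converges absolutely there.

**Proposition 3.2.1.** *Let $(\Phi_v)_{v\in S}$ be Schwartz–Bruhat functions. Suppose that at some place $w\in S$, the function $\Phi_w$ vanishes off $\Omega$ and $\hat\Phi_w$ vanishes off $\Omega^*$. Put $\pi_{\mathbf s}=\pi|\cdot|^{\mathbf s}$. Then*
$$\sum_{\kappa\in\mathcal K}D^{\kappa,S}(\pi_{\mathbf s})\prod_{v\in S}Z_v^\kappa(\Phi_v,\pi_{\mathbf s})\quad\text{and}\quad\sum_{\kappa\in\mathcal K}D^{*\kappa,S}(\pi_{\mathbf s}^*)\prod_{v\in S}Z_v^{*\kappa}(\hat\Phi_v,\pi_{\mathbf s}^*)$$
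*extend to the same entire function of $\mathbf s$.*

*Proof.* Complete the $\Phi_v$ to an adelic function $\Phi$ by taking $1_{\mathcal O_v^n}$ outside $S$. The group $\bar M=M/A$ acts on $V_0$. It has the same rational and adelic orbits as $M$, because $A$ is split. Its stabilizers $\bar H_z$, for $z\in\Omega_0(K)$, are inner forms of $H/A$. They have no nontrivial $K$-characters, and they all have the same Tamagawa number.

Let $\omega_{\mathbf s}=\xi\,|\det_{V_0}|$, where $\xi$ is the product of the characters in Lemma 2.1.1(4), formed with $\pi_{\mathbf s}$. Put
$$I(\mathbf s)=\int_{\bar M(\mathbb A_K)/\bar M(K)}\omega_{\mathbf s}(m)\sum_{z\in\Omega_0(K)}\Phi^P(mz)\,dm .$$

Write an invariant volume form on $\Omega_0$ as $dz/j(z)$. For rational $z$, the product formula gives $\omega_{\mathbf s}(m)=\varrho(mz)|j(mz)|$. Consider the quotient of the Tamagawa measures on the open orbit $\bar M(\mathbb A_K)z$. It is the restriction of a product of multiples of the measures $|dz/j|_v$. This product does not depend on $z$, since the convergence factors depend only on the Galois module of characters of $\bar H_z$.

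Unfolding $I(\mathbf s)$ and applying Lemmas 3.1.1(2) and 2.1.1(2), we find a positive constant times the first sum of the proposition. The same computation with absolute values justifies the unfolding when all $\operatorname{Re}s_i$ are large.

Define $I^*(\mathbf s)$ using $(\hat\Phi)^P$, $\Omega_0^*$ and $\omega_{\mathbf s}|\det_{V_0}|^{-1}$. By Lemma 2.1.1(4), it unfolds to the second sum when all $\operatorname{Re}s_i$ are very negative. The constant is the same, because $\phi$ identifies the two homogeneous spaces.

The hypothesis at $w$ removes the singular terms from the Poisson formula on $V_0$. So $I$ and $I^*$ have the same integrand, by Lemma 2.1.1(3). Split the domain according to whether $\prod_i|\chi_i(m)|\ge1$ or not. The first part converges for all $\mathbf s$, locally uniformly, by comparison with $I(\mathbf s+(t,\dots,t))$ for large $t$. The second part does so by comparison with $I^*(\mathbf s-(t,\dots,t))$. Their sum is the required entire function. □

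## 4. The unramified case

Fix $\kappa\in\mathcal P$, of order dividing $h$, and an isomorphism $\bar{\mathbb Q}_\ell\simeq\mathbb C$. Frobenius elements are geometric. Let $\mathbb L$ be the Galois character with $\mathbb L(\mathrm{Fr}_v)=q_v$.

### 4.1 A cohomological formula

Choose an embedded resolution $Y\to V$ of $f=0$ over $k$ which is an isomorphism over $\Omega$. Let $Y_e$ be the smooth components of the boundary. Let $\mathbf l_e\in\mathbb N^r\setminus\{0\}$ be the order of $\mathbf f$ along $Y_e$, and $\nu_e-1$ the order of $dx$. The following is a twisted form of Denef's formula [Df].

**Lemma 4.1.1.** *There are virtual $\ell$-adic Galois representations $\mathsf H_{I,\mathbf o}$, indexed by sets $I$ of components and by $\mathbf o\in\{1,\dots,h\}^I$, with the following property. Put*
$$Z(g,\mathbf T)=\mathbb L(g)^{-n}\sum_{I,\mathbf o}\operatorname{tr}(g\mid\mathsf H_{I,\mathbf o})\prod_{e\in I}\frac{X_e^{o_e}}{1-X_e^h},\qquad X_e=\mathbb L(g)^{-\nu_e}\mathbf T^{\mathbf l_e}.$$
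*For almost all $v$ and all $j\geq1$, the integral $\int_{\mathcal O^n}\kappa(x)\prod_iT_i^{\operatorname{ord}f_i(x)}dx$ over $\mathbb F_{q_v^j}((t))$ equals $Z(\mathrm{Fr}_v^j,\mathbf T)$. Over $k_v$ it equals $Z(\mathrm{Fr}_v,\mathbf T)$.*

*Proof.* Work over a ring of $S$-integers where the resolution has good reduction and $h$ is invertible. Let $t_e$ be local equations of the $Y_e$. Let $U_I$ be the product of the punctured normal bundles of the $Y_e$, $e\in I$, over the open stratum of $\bigcap_{e\in I}Y_e$.

For $\mathbf o\in\mathbb Z_{>0}^I$, consider the scheme over $(Y\setminus\bigcup_{e\notin I}Y_e)\times\mathbb A^1_\tau$ given locally by $t_e=\tau^{o_e}u_e$, with $u_e$ invertible. It is smooth. The divisor $\tau=0$ is $U_I$, and its complement maps to $\Omega$. The residue of $\beta$ along this divisor lies in $H^1(U_I,\mathbb Z/h)$ and defines a rank one sheaf $\mathcal L_{I,\mathbf o}$.

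Let $\varpi$ be a uniformizer of the local field, and let $\mathbb F$ be its residue field. A point $y\in Y(\mathcal O)$ with contact orders $\mathbf o$ lifts uniquely to this scheme with $\tau=\varpi$. The lift is transverse to $\tau=0$. By functoriality of residues, $\kappa(y)$ is the trace function of $\mathcal L_{I,\mathbf o}$ (or of its dual, according to conventions) at the reduction of the lift. Each point of $U_I(\mathbb F)$ accounts for a set of volume $|\mathbb F|^{-n-\sum o_e\nu_e}$ in $\mathcal O^n$.

These trace functions depend only on $\mathbf o$ modulo $h$. Indeed, henselize $Y$ at a point of the stratum. By purity, the cohomology of the complement of the boundary is generated, over that of the residue field, by the Kummer classes of the $t_e$. So $\beta(y)$ depends only on the reduction of $y$ and on the $t_e(y)$ modulo $h$-th powers.

Take for $\mathsf H_{I,\mathbf o}$ the alternating sum of the compactly supported cohomology groups of $\mathcal L_{I,\mathbf o}$ over $\bar k$. Summing the geometric series and applying the Lefschetz trace formula proves the lemma. □

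### 4.2 Absence of zeros

Fix a good place $v$ of residual characteristic $p$. Put $q=q_v$, $K=\mathbb F_q(t)$ and
$$W_j(\mathbf T)=Z(\mathrm{Fr}_v^j,\mathbf T)/Z(\mathrm{Fr}_v^j,0).$$

Let $\chi_0$ be a character of $\mathbb F_p^\times$ of order $p-1$, and $\psi_0$ a nontrivial character of $\mathbb F_p$. Let $\vartheta$ be the Hecke character of $K$ whose value at a place $u\ne0,\infty$ is $\chi_0(\mathrm N\,t)\,\psi_0(\operatorname{Tr}t)$. Here norm and trace go from the residue field of $u$ to $\mathbb F_p$. The conductor of $\vartheta$ is $(0)+2(\infty)$.

Take $\pi_i=\vartheta|\cdot|^{s_i}$ and $T_i=q^{-s_i}$. Then
$$D^{\kappa,S}=\prod_{u\notin S}W_{\deg u}\bigl(\vartheta(u)T_1^{\deg u},\dots,\vartheta(u)T_r^{\deg u}\bigr).$$

**Lemma 4.2.1.** *Let $\Sigma$ be a separating set not containing $0$ or $\infty$. For every finite $S\supset\Sigma\cup\{0,\infty\}$, the series $D^{\kappa,S}$ is a polynomial in $\mathbf T$.*

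*Proof.* At $\infty$, write $\vartheta(1+z)=\psi'(cz)$ for $z\in\mathfrak p$, where $\psi'$ has conductor $\mathcal O$ and $c$ has valuation $-2$. Put
$$\Phi_\infty(x_0+z)=1_{\mathfrak p\mathcal O^n}(z)\,\psi'(-c\langle z,\phi(x_0)\rangle).$$
The function $\Phi_\infty\,\vartheta(f)$ is constant on the support of $\Phi_\infty$. Hence all the $Z_\infty^{\kappa'}(\Phi_\infty,\pi)$, for $\kappa'\in\mathcal K$, equal the same nonzero constant. The Fourier transform is supported in a scalar multiple of $\phi(x_0)+\mathfrak p\mathcal O^n$, which lies in $\Omega^*$.

At $u\in\Sigma$, choose for each orbit $O$ the indicator function of a small ball in $O$. Its integral $Z_u^{\kappa'}$ is $\kappa'_u(O)$ times a nonzero monomial in $\mathbf T$. A combination of these functions with monomial coefficients therefore has $Z_u^{\kappa'}=1$ if $\kappa'_u=\kappa_u$, and $Z_u^{\kappa'}=0$ otherwise. At the other places of $S$, take the indicator function of a small ball around $x_0$.

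By linearity, Proposition 3.2.1 shows that $D^{\kappa,S}$ is holomorphic on $(\mathbb C^\times)^r$. It is a power series in $\mathbf T$. By the dual expression, it is also a monomial times a power series in $\mathbf T^{-1}$. The Laurent expansion is unique, so $D^{\kappa,S}$ is a polynomial. □

**Proposition 4.2.2.** *For all large $j$, the function $1/W_j$ is a polynomial.*

*Proof.* Fix $S$ as in the lemma. Write the Euler factor at $u\notin S$ as a quotient $A_u/B_u$ of coprime polynomials. Let $\wp$ be an irreducible polynomial, and let $S'$ be a finite set of places $u\notin S$ such that $\wp$ divides $A_u$. We have
$$D^{\kappa,S}=D^{\kappa,S\cup S'}\prod_{u\in S'}A_u/B_u,$$
and $D^{\kappa,S\cup S'}$ is a polynomial. So $\wp^{|S'|}$ divides $D^{\kappa,S}$.

This polynomial is nonzero, since its constant term is $1$. Hence only finitely many $A_u$ are nonconstant. The substitution $T_i\mapsto\vartheta(u)T_i^{\deg u}$ preserves coprimality, and $K$ has places of every degree. The proposition follows. □

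### 4.3 Construction of the Artin representations

Let $\mathcal G$ be the Zariski closure of the Galois group acting on $\mathbb L$, on the $\mathsf M_a(G)$ and $\mathsf M_a(H)$, and on the semisimplified cohomology groups of §4.1. Let $\Gamma$ be its component group and $R(\Gamma)$ the ring of virtual characters of $\Gamma$.

The coefficients of the power series $Z(g,\mathbf T)$ are virtual characters of $\mathcal G$. Frobenius elements are Zariski dense in $\mathcal G$. So (1.2) holds for all $g$, in the form
$$Z(g,0)=\prod_a\det(1-\mathbb L(g)^{-a}g\mid\mathsf M_a).\tag{4.1}$$

**Proposition 4.3.1.** *There are finitely many $N_{\lambda,a}\in R(\Gamma)$, with $\lambda\ne0$ and $a\ge1$, such that*
$$Z(g,\mathbf T)=Z(g,0)\prod_{\lambda,a}\det\bigl(1-\mathbb L(g)^{-a}\mathbf T^\lambda g\mid N_{\lambda,a}\bigr)^{-1}.$$

*Proof.* *Step 1: the inverse is a polynomial on each component.* Put $y=\mathbb L(g)^{-1}$ and $\Xi=\prod_e(1-y^{h\nu_e}\mathbf T^{h\mathbf l_e})$. Choose an integer $t\geq1$ divisible by all nonzero entries of the $\mathbf l_e$, and write $y=u^t$. Then $\Xi$ is a product of factors $1-\zeta u^b\mathbf T^{\lambda_0}$, where $\zeta$ is a root of unity, $b\ge1$ and $\lambda_0$ is primitive. For $u\neq0$, these factors are irreducible in $\mathbf T$.

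For each subproduct $P(u,\mathbf T)$, let $X_P\subset\mathcal G$ be the set of $g$ such that $P(u,\mathbf T)Z(g,\mathbf T)=Z(g,0)$ for some $u$ with $u^t=y$. It is closed, being the image of a closed set under a finite map.

By Proposition 4.2.2, the union of the $X_P$ contains $\mathrm{Fr}_v^j$ for all large $j$. The Zariski closure of these powers is a closed subsemigroup, hence a group, so it contains $\mathrm{Fr}_v$. By density the union is all of $\mathcal G$. Thus each component $\sigma\in\Gamma$ lies in one of the sets $X_P$. Call the corresponding polynomial $P_\sigma$.

The polynomial $P_\sigma$ involves only powers of $u^t$. To see this, evaluate it at Frobenius elements in $\sigma$ attached to places of degree one over large primes $p$. Its coefficients then lie in $\mathbb Q(\mu_h)$, whereas $u=p^{-1/t}$ has degree $t$ over any fixed cyclotomic field. So $P_\sigma\in\mathbb C[y,\mathbf T]$, and $P_\sigma$ divides $\Xi$ in this ring.

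*Step 2: the coefficients are virtual characters.* By (4.1) and Step 1, each coefficient of $Z(g,\mathbf T)$ is, on each component, a rational function of $y$. It is regular, so it is a Laurent polynomial in $y$.

The characters $\rho\otimes\mathbb L^a$, for $\rho$ irreducible on $\Gamma$ and $a\in\mathbb Z$, are distinct irreducible characters of $\mathcal G$. By their linear independence, the coefficient of each $y^a\mathbf T^\lambda$ in $Z$ lies in $R(\Gamma)$. Both $Z(g,\mathbf T)$ and $Z(g,0)$ are power series in $(y,\mathbf T)$ with constant term $1$. So their quotient $P_\sigma$ also has coefficients in $R(\Gamma)$.

Induction on the total degree now gives a unique factorization
$$P_\sigma=\prod_{\lambda,a}\det(1-y^a\mathbf T^\lambda\sigma\mid N_{\lambda,a}),\qquad N_{\lambda,a}\in R(\Gamma).$$
Only $\lambda\ne0$ and $a\ge1$ occur, since this is true of the nonconstant monomials of $P_\sigma$.

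*Step 3: the product is finite.* Since $P_\sigma$ divides $\Xi$, it is a product of a bounded number of factors $1-\zeta y^a\mathbf T^\lambda$. Here $\zeta$ is a root of unity and $w=(\lambda,a)$ lies in a finite set of primitive vectors. Fix $w$, and let $p_j(\sigma)$ be the sum of the $\zeta^j$ over the factors with exponent $w$. These sums are bounded. Taking logarithms and applying Möbius inversion gives
$$j\,N_{jw}(\sigma)=\sum_{i\mid j}\mu(i)\,p_{j/i}(\sigma^i).$$
For large $j$, all values of $N_{jw}$ thus have absolute value less than $1$. A virtual character with this property is zero. □

Together with Lemma 4.1.1, this proves (i).

For $\kappa=1$, the integral in (i) equals $1$ at $\mathbf s=0$. By density, $Z(g,(1,\dots,1))=1$ for all $g$. So $P_\sigma(y,1,\dots,1)$ is the right side of (4.1). Uniqueness of the factorization proves (iv).

### 4.4 Positivity

**Proposition 4.4.1.** *Every eigenvalue $\zeta$ of an element $\sigma\in\Gamma$ has multiplicity $n(\lambda,a,\zeta)\ge0$ in $N_{\lambda,a}$.*

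*Proof.* Choose a good place $v$ with Frobenius $\sigma$, such that $p-1>2\bar\lambda$ for all $\lambda$ that occur. For $0<e<p-1$, we have $L(\vartheta^e,X)=1+g_eX$, where $g_e$ is a Gauss sum over $\mathbb F_q$ and $|g_e|=q^{1/2}$. By the theorems of Stickelberger and Hasse–Davenport, there is a $p$-adic valuation with $\operatorname{ord}q=1$ and $\operatorname{ord}g_e=e/(p-1)$ for all such $e$.

By Proposition 4.3.1, the polynomial of Lemma 4.2.1 is
$$D^{\kappa,S}=\prod_{\lambda,a,\zeta}L^S\bigl(\vartheta^{\bar\lambda},\zeta q^{-a}\mathbf T^\lambda\bigr)^{n(\lambda,a,\zeta)} .$$
Write $\lambda=b\lambda_0$ with $\lambda_0$ primitive. The factor $1+g_{\bar\lambda}\zeta q^{-a}\mathbf T^\lambda$ vanishes simply on hypersurfaces $\mathbf T^{\lambda_0}=\xi$, where
$$\log_q|\xi|=\frac{a-1/2}{b},\qquad\operatorname{ord}\xi=\frac ab-\frac{\bar\lambda_0}{p-1}.$$
These two numbers determine $b$ and $a$, and then $\xi$ determines $\zeta$. So no other factor of this type vanishes on the same hypersurface.

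The Euler factors removed at the places of $S$ vanish only where $\log_q|\xi|=\operatorname{ord}\xi$. That would require $2\bar\lambda=p-1$, which is excluded. Hence $n(\lambda,a,\zeta)$ is the order of a polynomial along a hypersurface. □

## 5. The coefficients of the functional equation

We return to $K=k$. The group $\prod_{v\nmid\infty}\mathcal O_v^\times$ injects into the idèle class group, and so does any finite product of groups $k_v^\times$. By Pontryagin duality, we can therefore prescribe a Hecke character on a compact subgroup of either group.

### 5.1 Existence

**Proposition 5.1.1.** *For every $v$ there is a nonzero meromorphic function $\gamma_v^\kappa$ such that $Z_v^{*\kappa\epsilon}(\hat\Phi,\pi^*)=\gamma_v^\kappa(\pi)Z_v^\kappa(\Phi,\pi)$ for all $\Phi$. For deep $\pi$, it equals the right side of (2.1) at $x=x_0$. If a Hecke character $\pi$ is deep at all places of a separating set $\Sigma\subset S$, then*
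$$D^{\kappa,S}(\pi)=\prod_{v\in S}\gamma_v^\kappa(\pi_v)\cdot D^{*\kappa\epsilon,S}(\pi^*).\tag{5.1}$$

*Proof.* For $u\in\Sigma$, choose a point $x$ in each orbit and put
$$\Phi_u=\frac1{|E_u|}\sum_x\frac{\kappa_u(x)^{-1}\,\Phi_x}{Z_u^1(\Phi_x,\pi_u)} .$$
Let $\Gamma_u$ be the right side of (2.1) at $x_0$. By Lemma 2.2.1 and (1.1), for every $\kappa'\in\mathcal K$ we have
$$Z_u^{\kappa'}(\Phi_u,\pi_u)=1_{\kappa'_u=\kappa_u},\qquad Z_u^{*\kappa'}(\hat\Phi_u,\pi_u^*)=\Gamma_u\,1_{\kappa'_u=\kappa_u\epsilon_u}.$$
The coefficients of $\Phi_u$ are exponential functions of $\mathbf s$, so Proposition 3.2.1 applies by linearity. Only one term survives on each side:
$$D^{\kappa,S}(\pi)\prod_{v\in S\setminus\Sigma}Z_v^\kappa(\Phi_v,\pi_v)=\prod_{u\in\Sigma}\Gamma_u\cdot D^{*\kappa\epsilon,S}(\pi^*)\prod_{v\in S\setminus\Sigma}Z_v^{*\kappa\epsilon}(\hat\Phi_v,\pi_v^*).$$
This shows that both Euler products continue meromorphically. Neither is identically zero. Varying one $\Phi_v$ proves the local functional equation at $v\notin\Sigma$.

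We may choose $\Sigma$ to avoid any given $v$, and we may prescribe $\pi_v$ up to a twist by $|\cdot|^{\mathbf s}$. So the local equation holds for all $v$ and all $\pi_v$. Testing it on $\Phi_{x_0}$ gives the value for deep characters, and (5.1) follows. □

Let $v$ be archimedean and $\iota:k_v\to\mathbb C$ an embedding. Let $s_i$ be the exponent of $\iota$ in $\pi_i$. Apply the functional equation to $\mathbf f^{*\mathbf m}(\partial)\Phi$ and integrate by parts. This gives
$$\gamma_v^\kappa(\pi)/\gamma_v^\kappa(\pi\iota^{\mathbf m})=C^{\mathbf d\cdot\mathbf m}\,b_{\mathbf m}(\mathbf s),\tag{5.2}$$
where $C$ depends only on $\psi_v$ and $\iota$. The case $V=k$ of (5.2) is the corresponding relation for Tate's factor.

### 5.2 A product formula

Put
$$R_v(\pi)=\gamma_v^\kappa(\pi)\Big/\Bigl(\prod_i\pi_i(\alpha_i)\prod_{\lambda,a}\gamma_v(a,\pi^\lambda\otimes N_{\lambda,a})\Bigr).$$
We must show that $R_v$ is constant.

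From now on, $S$ consists of the archimedean places and of all places above a finite set of primes. It is taken large enough that (i) holds and the $\alpha_i$ are units outside $S$.

**Proposition 5.2.1.** *If $\pi$ is unramified outside $S$ and deep at a separating set $\Sigma\subset S$, then $\prod_{v\in S}R_v(\pi_v)=1$. Moreover $\sum n_{\lambda,a}\lambda=\mathbf d$.*

*Proof.* By (i), we have $D^{\kappa,S}(\pi)=\prod L^S(a,\pi^\lambda\otimes N_{\lambda,a})$. Comparing (5.1) with the functional equation of these $L$-functions gives
$$\prod_{v\in S}R_v(\pi_v)=\frac{\prod_{\lambda,a}L^S(1-a,\pi^{-\lambda}\otimes N_{\lambda,a}^\vee)}{D^{*\kappa\epsilon,S}(\pi^*)}.$$
Restrict this to a generic line $\pi|\cdot|^{s\mathbf m}$, where $\mathbf m$ has positive integer entries, and let $\operatorname{Re}s$ be very negative.

The right side is then an absolutely convergent series $F(s)=\sum a_jj^s$ with $a_1=1$. It is supported on integers prime to $S$. The product of the $R_v$ over finite $v\in S$ is a product of rational functions of the $q_v^s$. So it has the form $C'B^sF'(s)$, where $F'$ is a series of the same kind, supported on integers composed of primes below $S$.

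The archimedean product is therefore $R_\infty(s)=C'^{-1}B^{-s}F_1(s)$, with $F_1=F/F'$. By (5.2), the quotient $R_\infty(s+2)/R_\infty(s)$ is a rational function. It tends to $B^{-2}$ exponentially fast as $s\to-\infty$, so it is constant.

Hence $F_1$ has period $2$. Since it tends to $1$, it equals $1$. Thus $F=F'$, and by comparing supports $F=1$.

The rational function above has degree $2[k:\mathbb Q]\,(\sum n_{\lambda,a}\lambda-\mathbf d)\cdot\mathbf m$. This is zero for all $\mathbf m$, which gives the last assertion. □

### 5.3 The result

Let $u$ be a finite place and let $\pi$ be deep at $u$, with parameter $c$. We use Deligne's stability theorem [De, Lemme 4.16]. It says that if $N$ is a Galois representation and $\theta$ is sufficiently ramified with parameter $c'$, then
$$\gamma_u(s,\theta\otimes N)=\det N(c')^{-1}\,\gamma_u(s,\theta)^{\dim N}.$$
The computation of Lemma 2.2.1 for $V=k$ gives
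$$\gamma_u(a,\pi^\lambda)=\mathbf w(\bar\lambda c)\,|\bar\lambda c|^{1/2-a}\,\psi_u(\bar\lambda c)\,\pi^\lambda(\bar\lambda c)^{-1}.$$
Combine these two formulas with (2.1) and the identity $\sum n_{\lambda,a}\lambda=\mathbf d$. We obtain
$$R_u(\pi)=|\Delta|^{1/2}\mathbf w(cQ_{x_0})^{-1}|c|^{-n/2}\prod_{\lambda,a}\det N_{\lambda,a}(\bar\lambda c)\bigl(\mathbf w(\bar\lambda c)^{-1}|\bar\lambda c|^{a-1/2}\bigr)^{n_{\lambda,a}}.\tag{5.3}$$
This depends on $\pi$ only through $c$.

*Proof of (ii) at a finite place $v$.* Let $\eta_v$ be a tuple of characters of $k_v^\times$ of finite order. By the Grunwald–Wang theorem [AT, Ch. X], it is the component at $v$ of a tuple $\eta$ of Hecke characters whose archimedean components are trivial.

Choose a separating set $\Sigma$ not containing $v$. Choose $S$ containing $v$, $\Sigma$ and the ramification of $\eta$. Let $\theta$ be a tuple of Hecke characters that is unramified at $v$ and outside $S$, and deep at the other finite places of $S$. Take the parameters so large that $\theta\eta$ is deep with the same parameters.

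Apply Proposition 5.2.1 to $\theta|\cdot|^{\mathbf s}$ and to $\theta\eta|\cdot|^{\mathbf s}$. The archimedean factors are the same in both products. By (5.3), so are the factors at the finite places other than $v$. Therefore
$$R_v(\eta_v|\cdot|^{\mathbf s})=R_v(|\cdot|^{\mathbf s}).$$
Unramified characters of finite order are Zariski dense among unramified characters. So $R_v(|\cdot|^{\mathbf s})$ is constant, and then $R_v$ is a constant $c_v$.

Now take in (5.3) a large $c\in\mathcal C$ that is a square and lies in the kernel of every $\det N_{\lambda,a}$. Since $R_v$ is constant, the total exponent of $|c|$ must vanish. This gives $\sum(2a-1)n_{\lambda,a}=n$ and
$$c_v=|\Delta|_v^{1/2}\,\mathbf w_v(Q_{x_0})^{-1}\prod_{\lambda,a}(\det N_{\lambda,a})_v(\bar\lambda)\,\bigl(\mathbf w_v(\bar\lambda)^{-1}\,|\bar\lambda|_v^{a-1/2}\bigr)^{n_{\lambda,a}}.\tag{5.4}$$
In particular, $c_v=1$ for almost all $v$. □

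### 5.4 The archimedean case

*Proof of (ii) at infinity.* Proposition 5.2.1 now reads
$$\prod_{v|\infty}R_v(\pi_v)=\prod_{v\nmid\infty}c_v^{-1}$$
for all Hecke characters that are deep at $\Sigma$. Fix their restriction to $\prod_{u\in\Sigma}\mathcal O_u^\times$. The group $k_\infty^\times\times\prod_{u\in\Sigma}\mathcal O_u^\times$ injects into the idèle class group. So the archimedean components of these characters are dense among the tuples of unitary characters of $k_\infty^\times$.

By continuity and analytic continuation, the identity holds for all $(\pi_v)_{v|\infty}$. The variables are independent, so each $R_v$ is a constant $c_v$, and $\prod_vc_v=1$. □

*Proof of (iii).* At an archimedean place, each $N_{\lambda,a}$ is a virtual sum of $n_{\lambda,a}$ characters of order at most two. Substitute (A) into (5.2), and apply (5.2) to each Tate factor. The powers of $C$ cancel, because $\sum n_{\lambda,a}\lambda=\mathbf d$. What remains is (iii). □

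With Proposition 4.4.1, this completes the proof of the Theorem.

## 6. Applications

### 6.1 The gamma matrix over a $p$-adic field

Let $G\subset GL(V)$ be given over a $p$-adic field $F$, with connected reductive generic stabilizer. Let $F_0$ be the algebraic closure of $\mathbb Q$ in $F$. It is henselian, it is dense in $F$, and it has the same absolute Galois group as $F$.

Reductive groups and their representations are defined over $\bar{\mathbb Q}$. So the conjugacy class of $G$ in $GL(V)$ is a smooth homogeneous variety defined over $F_0$. Its $F_0$-points are dense in its $F$-points, and the orbits of $GL(V)(F)$ are open. Hence, after a change of basis, $G$ is defined over a number field $k\subset F$ with $k_v=F$.

Enlarge $k$ inside $F_0$. We may then assume that the $f_i$ are irreducible over $F$, and that the decomposition group at $v$ has the same image in $\operatorname{Aut}\pi_1(H)$ as the whole Galois group. By (C1), every character of $E=E_v$ is now of the form $\kappa_v$ with $\kappa\in\mathcal P$. Fourier inversion on $E$ turns (ii) into the following statement, where $Z_O$ and $Z^*_{O'}$ are the integrals over single orbits.

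**Corollary 6.1.1.** *For every orbit $O'$,*
$$Z^*_{O'}(\hat\Phi,\pi^*)=\sum_O\Gamma_{O',O}(\pi)\,Z_O(\Phi,\pi),$$
*with $\Gamma_{O',O}$ given by (A) and (B).*

### 6.2 Poles

Kimura, Sato and Zhu [KSZ] related poles to roots of $b$-functions for irreducible regular spaces, using the classification. Here the relation follows from (i) and (iii).

**Corollary 6.2.1.** *Let $g=\mathbf f^{\mathbf m}$ be nonconstant. For almost all $v$ and every unitary character $\theta$ of $k_v^\times$, the real part of each pole of $\int_{\mathcal O_v^n}\theta(g)|g|^s\,dx$ is a root of the Bernstein–Sato polynomial of $g$. The order of the pole is at most the multiplicity of that root.*

*Proof.* Since $H$ is connected and the $f_i$ are squarefree and coprime, the $\chi_i$ span a saturated lattice of characters of $G$. By Lang's theorem, $\chi$ maps $G(\mathcal O_v)$ onto $(\mathcal O_v^\times)^r$ for almost all $v$. So the integral vanishes unless all $\theta^{m_i}$ are unramified.

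In that case apply (i) with $\kappa=1$. By Proposition 4.4.1, the factor indexed by $(\lambda,a)$ has poles of order at most $n_{\lambda,a}$, all with real part $-a/(\lambda\cdot\mathbf m)$. It is constant if $\lambda\cdot\mathbf m=0$. By (iii), the same index contributes $((\lambda\cdot\mathbf m)s+a)^{n_{\lambda,a}}$ to $b_{\mathbf m}(s\mathbf m)$. □

### 6.3 Examples

Suppose that $G$ and $H$ are split and $\kappa=1$. By (iv) and Proposition 4.4.1, every $N_{\lambda,a}$ is a trivial representation. The integers $a$ are the degrees of $G$, with those of $H$ removed.

In Table 1, $G$ is the image in $GL(V)$ of the group shown, and $r=1$. The $b$-functions are known [Ki], and in each case only one choice of the $\lambda$ is compatible with (iii). The gamma factor at every place is $c_v\,\pi(\alpha)\prod\gamma_v(a,\pi^\lambda)$, taken over the pairs listed.

**Table 1**

| Parabolic type | $(G,V)$ | Type of $H$ | Pairs $(\lambda,a)$ |
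|---|---|---|---|
| $(E_7,\alpha_6)$ | $Spin_{10}\times GL_2$ on $16\otimes2$ | $G_2A_1$ | $(1,1),(1,4),(1,5),(1,8)$ |
| $(E_7,\alpha_2)$ | $GL_7$ on $\Lambda^3$ | $G_2$ | $(1,1),(1,3),(2,4),(1,5),(2,7)$ |
| $(E_7,\alpha_5)$ | $SL_5\times GL_3$ on $\Lambda^2\otimes3$ | $A_1$ | $(1,1),(2,2),(2,3),(3,3),(3,4),(4,5)$ |
| $(E_8,\alpha_6)$ | $Spin_{10}\times GL_3$ on $16\otimes3$ | $A_1A_1$ | $(1,1),(2,3),(1,4),(3,5),(2,6),(3,8)$ |

The first two lines agree with the factors found in [Mu, §8.1 and §8.3]. The second was obtained there, over $p$-adic fields, for odd residual characteristic and for $\pi$ a quadratic character times $|\cdot|^s$. Neither restriction is needed here. The last two lines have $\mathfrak g_3\ne0$.
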